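\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,geometry,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\amin}{a_{\min}}
\def\1{\mathbf{1}}
\def\0{\mathbf{0}}

\title[An Ideal Formulation for Mean-Risk Optimization]
{A Compact Ideal Formulation for Mean-Risk Optimization with Indicator Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the epigraph of a diagonal conic quadratic function whose bounded
continuous variables are switched on and off by indicator variables. We describe
its convex hull in any dimension, both by lifted polymatroid inequalities in the
original space and by a semidefinite extended formulation whose size is polynomial
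in the size of the input. We also prove two limits on simpler descriptions. Already
in three variables, the convex envelope cannot be computed from the data by square
roots. Moreover, the polyhedral face given by the binary restriction may require
exponentially many inequalities in every linear extended formulation. This yields
polytopes with an exponential gap between linear and semidefinite extension
complexity.

\medskip\noindent
\textbf{Keywords:} Risk, indicator variables, polymatroid, convex hull,
semidefinite optimization, extension complexity.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Consider an investor who holds an amount $y_i$ of asset $i\in N$. If the losses
are independent and normal with means $\mu_i$ and variances $a_i$, then the
Value-at-Risk of the portfolio is $\mu'y+\Omega\sqrt{\sum_i a_iy_i^2}$, where
$\Omega$ depends on the confidence level. Fixed charges and limits on the number
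of assets are expressed with binary variables $x_i$ that force $y_i$ to zero when
asset $i$ is not held. Once the upper bounds are scaled to one, such models contain
the set
\[
F=\Big\{(x,y,z)\in\{0,1\}^N\times\R^N\times\R:\ r(y)\le z,\ \ \0\le y\le x\Big\},
\qquad r(y)=\sqrt{\sigma+\sum_{i\in N}a_iy_i^2},
\]
where $\sigma\ge0$ and $a_i>0$, $i\in N$.

Atamt\"urk and Jeon \cite{AJ} derive three classes of valid inequalities for $F$
and leave the description of $\conv(F)$ open. In this paper we answer their
question. Let $n=|N|$ and $\amin=\min_i a_i$.
\begin{itemize}
\item A single family of lifted polymatroid inequalities describes $\conv(F)$, and
it is separated exactly by one sort and one conic quadratic problem
(Theorem~\ref{thm:hull}). For $n\ge3$ it cannot, in general, be replaced by
finitely many inequalities written with square roots
(Proposition~\ref{prop:radical}).
\item Our main result is that $\conv(F)$ is the projection of a system of at most
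$1+\lceil\frac12\log_2(1+\sum_ia_i/\amin)\rceil$ linear matrix inequalities of
order $2n+2$, each accompanied by $O(n^2)$ linear constraints
(Theorem~\ref{thm:sdp}).
\item The face $y=x$ of $\conv(F)$ is a polyhedron, and one matrix inequality
suffices for it. Yet for $\sigma=0$ and $a_i=2^{i-1}$, each of its linear extended
formulations has $2^{\Omega(n)}$ inequalities (Theorem~\ref{thm:lp}).
\end{itemize}

\subsubsection*{Literature}

For $y=x$, Atamt\"urk and Narayanan \cite{AN} obtain the convex hull from the
theory of polymatroids \cite{Edmonds,Lovasz}. Atamt\"urk and G\'omez \cite{AG20}
add continuous variables that have no indicators. They give the convex hull when
these variables are unbounded and, in the bounded case, when there is one binary
and one continuous variable. The closest work to ours is by G\'omez \cite{Gomez},
who describes the convex hull with indicators and no upper bounds, gives valid
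inequalities for $F$, and proves that they are sufficient for $n=2$.
Table~\ref{tab:review} lists these results.

G\'omez and Han \cite{GH} show that minimizing out the continuous variables of a
convex submodular problem with indicators leaves a submodular set function, so
that optimization over $F$ is polynomial. Theorem~\ref{thm:hull} is a short step
from this fact, by the scheme of projecting and lifting used in \cite{AG23}.

Polynomial optimization does not by itself provide a compact formulation, and we
know of no earlier one even for $y=x$ with general $a$. Our formulation combines a
moment matrix with products of the bound constraints. Semidefinite relaxations are
exact for certain quadratic problems with nonpositive off-diagonal coefficients
\cite{KK}, but not in general once the variables are bounded \cite{ZW}. We recover
exactness by splitting the range of $r(y)$ into dyadic intervals.

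Fawzi et al.\ \cite{FGPRT} ask for polytopes with a large, for instance
exponential, gap between linear and semidefinite extension complexity. The largest
gap for polytopes that we know of is polynomial \cite{FSP}.
Theorem~\ref{thm:lp} gives an exponential one.

\begin{table}[h]
\centering\small
\caption{Convex hull results for $r(y)\le z$.}\label{tab:review}
\begin{tabular}{l|c|c}
\hline\hline
 & Earlier work & This paper\\ \hline
Pure $0$--$1$ & any $n$ \cite{AN} & compact formulation\\
Mixed, bounded, no indicators & two variables \cite{AG20} & any $n$, compact formulation\\
Indicators, unbounded & any $n$ \cite{Gomez} & --\\
Indicators, bounded (the set $F$) & $n\le2$ \cite{Gomez} & any $n$, compact formulation\\
\hline\hline
\end{tabular}
\end{table}

\subsubsection*{Notation}
We write $[k]=\{1,\dots,k\}$, with $[0]=\emptyset$, and let $N=[n]$ and
$N_0=N\cup\{0\}$. For $S\subseteq N$, its indicator vector is $\1_S$, and
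$v(S)=\sum_{i\in S}v_i$. The unit vectors are $e_i$, and $s^+=\max\{s,0\}$.
Finally, $D=\{(x,y):\0\le y\le x\le\1\}$.

\subsubsection*{Outline}
Section~\ref{sec:prelim} recalls the polymatroid inequalities and treats
optimization over $F$. Section~\ref{sec:cuts} describes $\conv(F)$ in the original
space. Section~\ref{sec:sdp} gives the semidefinite formulation, and
Section~\ref{sec:lp} the lower bound for linear formulations.
Section~\ref{sec:conclusion} states what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Polymatroid inequalities}

For a set function $g$ on $N$ and a permutation $((1),\dots,(n))$ of $N$, define
\begin{equation}\label{eq:pi}
S_k=\{(1),\dots,(k)\},\qquad \pi_{(k)}=g(S_k)-g(S_{k-1}).
\end{equation}
Given $x\in\R^N$, let $\lambda_k=x_{(k)}-x_{(k+1)}$ for $k\in N_0$, where
$x_{(0)}=1$ and $x_{(n+1)}=0$. Then
\begin{equation}\label{eq:chain}
\sum_{k\in N_0}\lambda_k=1,\qquad x=\sum_{k\in N_0}\lambda_k\1_{S_k},\qquad
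g(\emptyset)+\pi'x=\sum_{k\in N_0}\lambda_kg(S_k).
\end{equation}
If $x\in[0,1]^N$ and the permutation sorts $x$ in non-increasing order, then
$\lambda\ge\0$.

\begin{prop}[Edmonds \cite{Edmonds}, Lov\'asz \cite{Lovasz}]\label{prop:edmonds}
Let $g$ be submodular. The convex hull of $\{(\1_S,z):S\subseteq N,\ g(S)\le z\}$
is given by $x\in[0,1]^N$ and the inequalities $g(\emptyset)+\pi'x\le z$ for all
permutations of $N$.
\end{prop}

In particular, with $g(S)=\sqrt{\sigma+a(S)}$ this gives the convex hull of the
binary restriction
\[
K_\sigma=\big\{(x,z)\in\{0,1\}^N\times\R:\ \sqrt{\sigma+a'x}\le z\big\}.
\]

\subsection{Optimization}

For $d\in\R^N$ and $S\subseteq N$, let
\[
g_d(S)=\min\{r(y)-d'y:\ \0\le y\le\1_S\}.
\]
Since $r$ is non-decreasing on $\R^N_+$, we have $g_d=g_{d^+}$. So assume
$d\ge\0$, and put $\theta_i=d_i/a_i$. The identity
$r=\inf_{t>0}\{t/2+r^2/(2t)\}$ separates the variables:
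\begin{equation}\label{eq:G}
g_d(S)=\inf_{t>0}G(S,t),\qquad
G(S,t)=\frac t2+\frac{\sigma}{2t}-\sum_{i\in S}\phi_i(t),
\end{equation}
where
\[
\phi_i(t)=\max_{0\le v\le1}\Big\{d_iv-\frac{a_iv^2}{2t}\Big\}=
\begin{cases}d_i^2t/(2a_i)&\text{if }\theta_it\le1,\\
d_i-a_i/(2t)&\text{otherwise.}\end{cases}
\]
The maximum is attained at $v=\min\{1,\theta_it\}$, and $\phi_i$ is
non-decreasing. The next proposition is a special case of
\cite[Theorem~1]{GH}. We include a direct proof.

\begin{prop}\label{prop:submod}
The function $g_d$ is submodular.
\end{prop}
\begin{proof}
Let $S,S'\subseteq N$ and $t,t'>0$, where $t\ge t'$ by symmetry. Then
\[
G(S,t)+G(S',t')-G(S\cup S',t)-G(S\cap S',t')
=\sum_{i\in S'\setminus S}\big(\phi_i(t)-\phi_i(t')\big)\ge0.
\]
Thus $G(S,t)+G(S',t')\ge g_d(S\cup S')+g_d(S\cap S')$. Take the infimum over
$t,t'$.
\end{proof}

\begin{prop}\label{prop:opt}
The problem $\min\{c'x-d'y+z:(x,y,z)\in F\}$ can be solved with $O(n\log n)$
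arithmetic operations, comparisons and square roots.
\end{prop}
\begin{proof}
By \eqref{eq:G}, the optimal value is the infimum over $t>0$ of
\[
\frac t2+\frac\sigma{2t}+\sum_{i\in N}\min\{0,\,c_i-\phi_i(t)\}.
\]
If $\sigma=0$, we extend this function continuously to $t=0$, so that a minimizer
$t^*$ exists in all cases. Each summand has at most two breakpoints, and between
consecutive breakpoints the function has the form $\gamma_1t+\gamma_2+\gamma_3/t$.
Sort the breakpoints and scan them. Each update of $\gamma$ and each minimization
over a piece takes constant time. An optimal solution has $x_i=1$ exactly when
$c_i<\phi_i(t^*)$, and $y_i=x_i\min\{1,\theta_it^*\}$.
\end{proof}

\begin{remark}
The $O(n^2)$ algorithm in the arXiv version of \cite{AJ} rests on Proposition~4
there, which states that optimal supports are initial segments in the
non-decreasing order of $(c_i-d_i)/a_i$. This can fail. For $\sigma=1$, $a=(1,1)$,
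$c=(1,0.01)$ and $d=(1.25,0.2)$, the supports $\emptyset,\{1\},\{2\},\{1,2\}$ have
values of about $1$, $1.164$, $0.990$, $1.146$. We do not use that proposition,
and Remark~\ref{rem:AJ} confirms the inequality that is derived from it in
\cite{AJ}.
\end{remark}

\section{Lifted Polymatroid Inequalities}\label{sec:cuts}

\subsection{The convex hull in the original space}

Fix $d\in\R^N_+$ and a permutation of $N$, and let $\pi$ be given by \eqref{eq:pi}
for $g=g_d$. Since $g_d(\emptyset)=\sqrt\sigma$, the polymatroid inequality for
$g_d$ lifts to
\begin{equation}\label{eq:lifted}
\sqrt\sigma+\pi'x+d'y\le z.
\end{equation}
For $(x,y)\in D$, take a permutation that sorts $x$ in non-increasing order, and
define
\begin{equation}\label{eq:f}
f(x,y)=\min\Big\{\sum_{k\in N_0}\lambda_kr(v^k):\
\sum_{k\in N_0}\lambda_kv^k=y,\ \ \0\le v^k\le\1_{S_k},\ k\in N_0\Big\}.
\end{equation}
This is a conic quadratic problem with $O(n^2)$ variables.

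\begin{thm}\label{thm:hull}
The following are equivalent for $(x,y)\in D$ and $z\in\R$:
\begin{itemize}
\item[(i)] $(x,y,z)\in\conv(F)$;
\item[(ii)] $(x,y,z)$ satisfies \eqref{eq:lifted} for all $d\in\R^N_+$ and all
permutations of $N$;
\item[(iii)] $f(x,y)\le z$.
\end{itemize}
The left-hand side of \eqref{eq:lifted} is maximized by the sorting permutation and
the positive part of an optimal multiplier for the equations in \eqref{eq:f}.
\end{thm}
\begin{proof}
A point $(\1_S,y,z)\in F$ satisfies $z-d'y\ge g_d(S)\ge\sqrt\sigma+\pi(S)$ by
Propositions~\ref{prop:edmonds} and \ref{prop:submod}. Hence (i) implies (ii).

Problem \eqref{eq:f} is feasible: take $v^k_i=y_i/x_i$ for $i\in S_k$, with
$0/0=0$. For an optimal solution, \eqref{eq:chain} gives
$(x,y,f(x,y))=\sum_k\lambda_k(\1_{S_k},v^k,r(v^k))\in\conv(F)$. Hence (iii)
implies (i).

The objective of \eqref{eq:f} is finite and convex and its constraints are linear.
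Therefore the equations have a multiplier $d\in\R^N$ \cite[Theorem~28.2]{Rock},
and
\[
f(x,y)=d'y+\sum_k\lambda_kg_d(S_k)\le(d^+)'y+\sum_k\lambda_kg_{d^+}(S_k).
\]
By \eqref{eq:chain}, the last expression is the left-hand side of
\eqref{eq:lifted} for $d^+$. Hence (ii) implies (iii). No left-hand side exceeds
$f(x,y)$, because $(x,y,f(x,y))\in\conv(F)$, and the last claim follows.
\end{proof}

\begin{remark}\label{rem:AJ}
Let $\sigma_{(k)}=\sigma+a(S_k)$ and $d_{(i)}=a_{(i)}/\sqrt{\sigma_{(i)}}$. At
$y=\1_{S_k}$ we have $\partial r/\partial y_i\le d_i$ for all $i\in S_k$, so
$g_d(S_k)=\sqrt{\sigma_{(k)}}-d(S_k)$. For this one choice of $d$, inequality
\eqref{eq:lifted} is the lifted linear polymatroid inequality of \cite{AJ}.
\end{remark}

\subsection{Inequalities in closed form}

The three classes in \cite{AJ} are finite. Each member can be written as
$\varphi(x,y)\le z$, where $\varphi$ is formed from the variables, the data and
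rational constants by arithmetic operations, square roots and maxima. We say that
such an inequality is in \emph{closed form}. The next example shows why the
continuous parameter $d$ cannot be eliminated in favor of such inequalities.

\begin{example}\label{ex:three}
Let $\sigma=1$, $a=(1,4,7)$, $\bar x=(11,5,2)/11$ and $\bar y=(8,3,2)/11$. Then
$\lambda=(0,6,3,2)/11$. Let $p\approx1.2251$ be a root in $(1,5/4)$ of
\[
q(s)=s^2+s^2(2-s)^2-4(2-s)^2=s^4-4s^3+s^2+16s-16,
\]
and let $t=\sqrt{1+p^2/4}$. The vectors $v^0=\0$ and
\[
v^1=\Big(\frac p2,\,0,\,0\Big),\qquad v^2=\Big(2-p,\,\frac{2-p}2,\,0\Big),\qquad
v^3=\Big(1,\,\frac{3p}4,\,1\Big)
\]
are feasible for \eqref{eq:f}. Using $q(p)=0$, we find $r(v^1)=t$,
$r(v^2)=2t(2-p)/p$ and $r(v^3)=3t$. Let $d=(p/2,\,p,\,7/3)/t$. Then
$\partial r/\partial y_i(v^k)=d_i$ for all $i\le k$, except that
$\partial r/\partial y_1(v^3)=1/(3t)<d_1$, where $v^3_1$ is at its upper bound. So
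each $v^k$ attains $g_d([k])$, the solution is optimal, and
\[
f(\bar x,\bar y)=\frac{3(p+2)\sqrt{p^2+4}}{11p}\approx1.684 .
\]
The continuous relaxation of $F$ only gives $z\ge r(\bar y)\approx1.435$.
\end{example}

\begin{prop}\label{prop:radical}
For every $n\ge3$ there are integer data for which no finite family of inequalities
in closed form, together with $(x,y)\in D$, describes $\conv(F)$.
\end{prop}
\begin{proof}
Take Example~\ref{ex:three}, with $a_i=1$ and $\bar x_i=\bar y_i=0$ for $i>3$. If
such a family existed, then $f(\bar x,\bar y)$ would equal
$\varphi(\bar x,\bar y)$ for one of its members. It would then be constructible,
that is, obtainable from $\Q$ by arithmetic and square roots. The Appendix shows
that it is not.
\end{proof}

\section{A Compact Semidefinite Formulation}\label{sec:sdp}

Problem \eqref{eq:f} depends on the order of $x$, so Theorem~\ref{thm:hull} does
not give a single convex formulation of polynomial size. In this section we
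construct one. The idea is to take second moments of the points of $F$ with the
weight $1/r(y)$. We illustrate it first on the binary restriction.

\subsection{The binary restriction}

\begin{prop}\label{prop:binary}
A point $(x,z)\in[0,1]^N\times\R$ lies in $\conv(K_0)$ if and only if there is a
symmetric matrix $W$ such that
\[
\begin{pmatrix}2z-\sum_{i\in N}a_iW_{ii}&x'\\ x&W\end{pmatrix}\succeq0,
\qquad W_{ij}\le W_{jj},\quad i\ne j.
\]
\end{prop}
\begin{proof}
For $(x,z)\in K_0$, take $W=xx'/\sqrt{a'x}$ if $x\ne\0$, and $W=0$ otherwise. As
the system is convex, this proves necessity.

Conversely, let $\pi\ge\0$ be given by \eqref{eq:pi} for $g(S)=\sqrt{a(S)}$, and
relabel so that the permutation is the identity. Since $\pi([j])^2=a([j])$,
\[
\pi'W\pi\le\sum_{j\in N}\big(\pi_j^2+2\pi_j\,\pi([j-1])\big)W_{jj}
=\sum_{j\in N}a_jW_{jj}.
\]
Multiplying the matrix inequality on both sides by $(1,-\pi)$ now gives
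$\pi'x\le z$. The claim follows from Proposition~\ref{prop:edmonds}.
\end{proof}

The bound on $\pi'W\pi$ is the computation behind the single machine scheduling
polyhedron \cite{Queyranne}. The case $\sigma>0$ is the face $x_0=1$ of a set of
the form $\conv(K_0)$ with one more variable and $a_0=\sigma$.

\subsection{Points with risk in an interval}

Put $a_0=\sigma$. All matrices in this subsection are indexed by $N_0$. Let $\cM$
be the cone of symmetric matrices $Z$ with
\[
Z_{0i}=Z_{ii},\qquad Z_{ij}\ge0,\qquad 0\le Z_{jj}-Z_{ij}\le Z_{00}-Z_{ii},
\qquad i,j\in N_0 .
\]
It contains $xx'$ for every binary vector $x$ with $x_0=1$.

For an interval $J=[l,u]$ with $0<l<u$, let $P_J$ be the cone of points
$(w,x,y,z)$ for which there are symmetric matrices $X,T,Q$ and a matrix $Y$ with
\begin{subequations}\label{eq:P}
\begin{align}
&T-lX\in\cM,\qquad uX-T\in\cM,\label{eq:Pa}\\
&X_{00}=w,\qquad X_{ii}=x_i,\qquad Y_{ii}=y_i\ge0,&&i\in N,\label{eq:Pb}\\
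&Y_{0j}=X_{0j},\qquad Y_{ij}\le X_{ij},&&i\in N,\ j\in N_0,\label{eq:Pc}\\
&\begin{pmatrix}Q&Y\\ Y'&T\end{pmatrix}\succeq0,\qquad
T_{00}+\sum_{i\in N_0}a_iQ_{ii}\le2z.\label{eq:Pd}
\end{align}
\end{subequations}
By \eqref{eq:Pa}, both $X$ and $T$ lie in $\cM$. Consequently
\begin{equation}\label{eq:bounds}
w\ge0,\qquad \0\le y\le x\le w\1,\qquad z\ge0\qquad\text{on }P_J .
\end{equation}
If $(x,y,z)\in F$ and $t=r(y)\in J$, then $(1,x,y,z)\in P_J$. To see this, append
$x_0=y_0=1$ and take $X=xx'$, $T=t\,xx'$, $Y=yx'$ and $Q=yy'/t$. The next
proposition shows that $P_J$ adds no points outside the convex hull when $J$ is
short enough.

\begin{prop}\label{prop:local}
Suppose that $u\le2l$ or $u^2\le\amin$. If $(1,x,y,z)\in P_J$, then
$(x,y,z)\in\conv(F)$.
\end{prop}
\begin{proof}
Relabel so that $x_1\ge\dots\ge x_n$, and fix $d\in\R^N_+$. By
Theorem~\ref{thm:hull}, \eqref{eq:chain} and \eqref{eq:G}, it suffices to find
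$t_0,\dots,t_n>0$ with
\[
\Delta:=2\Big(z-d'y-\sum_{k\in N_0}\lambda_kG([k],t_k)\Big)\ge0 .
\]

\emph{Step 1: choice of $t_k$.} Put $\theta_0=\infty$ and
$\nu_k(t)=\sum_{i=0}^ka_i\min\{\theta_i,1/t\}^2$. This function is continuous and
non-increasing in $t$, and it is non-decreasing in $k$. Let $t_k$ be the largest
$t\in J$ with $\nu_k(t)\ge1$, or $t_k=l$ if there is none. Write
$\nu_k=\nu_k(t_k)$, which is the median of $\nu_k(u)$, $1$ and $\nu_k(l)$. Then
$t_k$ and $\nu_k$ are non-decreasing in $k$, and
\begin{equation}\label{eq:ends}
\nu_k<1\ \Rightarrow\ t_k=l,\qquad\qquad \nu_k>1\ \Rightarrow\ t_k=u .
\end{equation}
For $i\in N_0$, let $\beta_{ik}=\min\{\theta_i,1/t_k\}$ if $k\ge i$, and
$\beta_{ik}=0$ if $k<i$. Then $\nu_k=\sum_ia_i\beta_{ik}^2$. Put
$\omega_k=\sum_ia_i\beta_{ik}$. For $1\le i\le k$, the two cases in the definition
of $\phi_i$ both give
$-2\phi_i(t_k)=2a_i\beta_{ik}-a_it_k\beta_{ik}^2-2d_i$. Also
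$\sigma/t_k=2a_0\beta_{0k}-a_0t_k\beta_{0k}^2$. Hence
\begin{equation}\label{eq:value}
2G([k],t_k)=t_k(1-\nu_k)+2\omega_k-2d([k]).
\end{equation}

\emph{Step 2: the matrix inequality.} Define $b^i\in\R^{N_0}$ by
$b^i_j=\beta_{ij}-\beta_{i,j-1}$. Thus $b^i_j=0$ for $j<i$, $b^i_i=\beta_{ii}$, and
\[
\delta_{ij}:=-b^i_j\ge0\qquad\text{for }j>i .
\]
Multiplying the matrix in \eqref{eq:Pd} on both sides by $(e_i,-b^i)$ gives
$Q_{ii}\ge2\sum_jb^i_jY_{ij}-(b^i)'Tb^i$. For $i\in N$, \eqref{eq:Pb},
\eqref{eq:Pc} and $a_i\beta_{ii}\le d_i$ give
\[
a_i\sum_jb^i_j(Y_{ij}-X_{ij})\ \ge\ a_i\beta_{ii}(y_i-x_i)\ \ge\ d_i(y_i-x_i),
\]
and for $i=0$ the left-hand side is zero. With $H=\sum_{m\in N_0}a_mb^m(b^m)'$, it
follows that
\begin{equation}\label{eq:first}
2z-2d'y\ \ge\ T_{00}-2d'x+2\sum_{i,j}a_ib^i_jX_{ij}-\sum_{i,j}H_{ij}T_{ij}.
\end{equation}

For $i<j$, put $\bar X_{ij}=X_{jj}-X_{ij}$ and $\bar T_{ij}=T_{jj}-T_{ij}$. Both
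vanish when $i=0$. Let $\tau_k=T_{kk}-T_{k+1,k+1}$, with diagonal entries of index
$n+1$ read as zero. We have $\sum_{j\le k}\sum_ia_ib^i_j=\omega_k$ and
$\sum_{i,j\le k}H_{ij}=\nu_k$. Summation by parts therefore gives
\begin{align*}
\sum_{i,j}a_ib^i_jX_{ij}&=\sum_k\omega_k\lambda_k+\sum_{1\le i<j}a_i\delta_{ij}\bar X_{ij},\\
\sum_{i,j}H_{ij}T_{ij}&=\sum_k\nu_k\tau_k-2\sum_{1\le i<j}H_{ij}\bar T_{ij}.
\end{align*}
Moreover, $T_{00}=\sum_k\tau_k$ and $d'x=\sum_k\lambda_kd([k])$. Substituting into
\eqref{eq:first} and using \eqref{eq:value}, we obtain
\begin{equation}\label{eq:second}
\Delta\ \ge\ \sum_k(1-\nu_k)(\tau_k-t_k\lambda_k)
+2\sum_{1\le i<j}\big(H_{ij}\bar T_{ij}+a_i\delta_{ij}\bar X_{ij}\big).
\end{equation}

\emph{Step 3: the ends of the interval.} Let $A=T-lX$ and $C=uX-T$. By
\eqref{eq:ends}, the first sum in \eqref{eq:second} equals
\[
\sum_k(1-\nu_k)^+(A_{kk}-A_{k+1,k+1})+\sum_k(\nu_k-1)^+(C_{kk}-C_{k+1,k+1}).
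\]
The second of these sums is nonnegative by summation by parts, since $\nu_k$ is
non-decreasing and $C_{kk}\ge0$. The first equals
\[
(1-\nu_n)^+A_{00}+\sum_{i\in N}\epsilon_i(A_{00}-A_{ii}),\qquad
\epsilon_i:=(1-\nu_{i-1})^+-(1-\nu_i)^+\ge0 .
\]
It therefore remains to show, for each $i\in N$, that
\[
\Gamma_i:=\epsilon_i(A_{00}-A_{ii})
+2\sum_{j>i}\big(H_{ij}\bar T_{ij}+a_i\delta_{ij}\bar X_{ij}\big)\ge0 .
\]
From $A,C\in\cM$ we know that $A_{00}\ge A_{ii}$ and, for $j>i$,
\begin{equation}\label{eq:bars}
0\le l\bar X_{ij}\le\bar T_{ij}\le u\bar X_{ij},\qquad
\bar T_{ij}-l\bar X_{ij}\le A_{00}-A_{ii}.
\end{equation}

\emph{Step 4: the sign of $\Gamma_i$.} Write $\beta=\beta_{ii}$ and
$\kappa=\sum_{m<i}a_m\delta_{mi}\ge0$. If $m<i$ and $\delta_{mi}>0$, then
$\theta_m>1/t_i$, and so $\delta_{mj}=1/t_{j-1}-1/t_j\ge\delta_{ij}$ for all $j>i$.
Hence
\begin{equation}\label{eq:H}
H_{ij}=\sum_{m<i}a_m\delta_{mi}\delta_{mj}-a_i\beta\delta_{ij}
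\ \ge\ (\kappa-a_i\beta)\,\delta_{ij},\qquad j>i .
\end{equation}
If $\delta_{ij}=0$ for all $j>i$, this proves $\Gamma_i\ge0$.

Otherwise $\beta_{in}<\beta\le\theta_i$, so that $\beta_{in}=1/t_n$ and
\[
1/u\le\beta_{in}<\beta\le1/t_i\le1/l .
\]
In particular $t_i<u$, and $\nu_i\le1$ by \eqref{eq:ends}. This gives
$a_i/u^2<a_i\beta^2\le\nu_i\le1$, so $u^2>\amin$. By hypothesis, then, $u\le2l$.
Thus $\beta\le2/u$ and
\begin{equation}\label{eq:half}
\sum_{j>i}\delta_{ij}=\beta-\beta_{in}\le\beta-1/u\le\beta/2 .
\end{equation}
Since $\nu_i\le1$, we also have
\begin{equation}\label{eq:mass}
\epsilon_i=\nu_i-\nu_{i-1}
=a_i\beta^2-\sum_{m<i}a_m\delta_{mi}(\beta_{m,i-1}+\beta_{mi})
\ \ge\ a_i\beta^2-2\kappa/l .
\end{equation}
Combining \eqref{eq:bars}, \eqref{eq:H} and \eqref{eq:half}, we get
\[
\Gamma_i\ \ge\ 2\sum_{j>i}\delta_{ij}
\Big[\frac{\epsilon_i}{\beta}(\bar T_{ij}-l\bar X_{ij})
+(\kappa-a_i\beta)\bar T_{ij}+a_i\bar X_{ij}\Big].
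\]
By \eqref{eq:bars}, each bracket equals $\bar X_{ij}h(t)$ for some $t\in J$, where
\[
h(t)=\epsilon_i\,\frac{t-l}{\beta}+\kappa t-a_i(\beta t-1).
\]
Clearly $h(t)\ge0$ if $\beta t\le1$. Suppose that $\beta t>1$. From $\beta l\le1$
we get $(t-l)/\beta\ge(\beta t-1)/\beta^2$. From $l\ge t/2$ and
$(\beta t-2)^2\ge0$ we get $lt\beta^2\ge(\beta t)^2/2\ge2(\beta t-1)$. Therefore
\[
h(t)\ \ge\ (\beta t-1)\Big(\frac{\epsilon_i+2\kappa/l}{\beta^2}-a_i\Big)\ \ge\ 0
\]
by \eqref{eq:mass}. Thus $\Gamma_i\ge0$, and the proof is complete.
\end{proof}

\subsection{The full set}

We now cover the range of $r$ by admissible intervals and take the disjunctive
union \cite{CS}. Let
\[
l_1=\sqrt{\max\{\sigma,\amin\}},\qquad
R=\Big\lceil\tfrac12\log_2\big(1+a(N)/\amin\big)\Big\rceil ,
\]
and let $P_s=P_J$ with $J=[2^{s-1}l_1,\,2^sl_1]$ for $s\in[R]$. Finally, let
\[
P_0=\begin{cases}
\{0\}&\text{if }\sigma\ge\amin,\\
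P_J\text{ with }J=[\sqrt\sigma,\,l_1]&\text{if }0<\sigma<\amin,\\
\{(w,x,\0,z):\ \0\le x\le w\1,\ z\ge0\}&\text{if }\sigma=0.
\end{cases}
\]

\begin{thm}\label{thm:sdp}
For all $\sigma\ge0$ and $a>\0$,
\[
\conv(F)=\big\{(x,y,z):\ (1,x,y,z)\in P_0+P_1+\dots+P_R\big\}.
\]
This formulation has at most $R+1$ linear matrix inequalities of order $2n+2$, and
$O(Rn^2)$ variables and linear constraints.
\end{thm}
\begin{proof}
Let $(w,x,y,z)\in P_s$. If $w>0$, then $(x,y,z)/w\in\conv(F)$. This is
Proposition~\ref{prop:local}, except for $s=0$ and $\sigma=0$, where it is
immediate. If $w=0$, then $x=y=\0$ and $z\ge0$ by \eqref{eq:bounds}. Increasing $z$
preserves membership in $\conv(F)$, so the right-hand side is contained in
$\conv(F)$.

The right-hand side is convex, so for the converse it suffices to consider
$(x,y,z)\in F$. We have
\[
\sigma\le r(y)^2\le\sigma+a(N)\le l_1^2\big(1+a(N)/\amin\big)\le(2^Rl_1)^2 .
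\]
Hence $r(y)$ lies in one of the intervals used, and $(1,x,y,z)$ lies in the
corresponding cone, unless $\sigma=0$ and $r(y)<l_1$. In that case, if $y=\0$, then
$(1,x,y,z)\in P_0$. If $y\ne\0$, let $\gamma=r(y)/l_1\in(0,1)$ and write
\[
(x,y,z)=(1-\gamma)\,(x,\0,0)+\gamma\,(x,y/\gamma,z/\gamma).
\]
Here $y_i/\gamma\le l_1/\sqrt{a_i}\le1$, so the last point belongs to $F$, and
$r(y/\gamma)=l_1$. Thus $(1,x,y,z)\in P_0+P_1$.
\end{proof}

\begin{remark}
The endpoints may be taken to be powers of two, at the cost of one more interval.
For rational data the formulation is then rational and has size polynomial in the
input. If the ratios $a_i/a_j$ are polynomially bounded, then $R=O(\log n)$.
\end{remark}

\begin{remark}
Imposing $y_i=x_i$ for some indices and $x_i=1$ for the others defines a face of
$\conv(F)$. This face is the convex hull of the set with binary variables and
bounded continuous variables studied in \cite{AN,AG20}. Theorems~\ref{thm:hull}
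and \ref{thm:sdp} therefore settle that case as well.
\end{remark}

\section{Linear Extended Formulations}\label{sec:lp}

Since $\conv(K_0)$ is a polyhedron, one may ask whether the matrix inequality in
Proposition~\ref{prop:binary} can be replaced by polynomially many linear
constraints. It cannot. Let $a_i=2^{i-1}$ for $i\in N$, and consider the polytope
\[
B_n=\{(x,z)\in\conv(K_0):\ z\le2^n\}\subseteq\R^{n+1}.
\]
The lower bound below uses the dimension argument of Shoup and Smolensky
\cite{SS}, which Lokam \cite{Lokam} applied to square roots of primes. A related
argument with transcendence degrees bounds the extension complexity of generic
polygons \cite{FRT}.

\begin{thm}\label{thm:lp}
Let $n\ge5$. The polytope $B_n$ is the projection of a set defined by one linear
matrix inequality of order $n+1$ and $n^2+n+1$ linear inequalities. If $B_n$ is an
affine image of a polyhedron defined by $m$ inequalities and any number of
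equations, with arbitrary real coefficients, then
\[
m+1\ \ge\ \frac{2^{n/2}}{\sqrt2\,n}.
\]
\end{thm}
\begin{proof}
The first claim follows from Proposition~\ref{prop:binary}. For the second, we may
assume that $m+1\le2^{n/2}$. As $B_n$ is bounded, the affine map is constant along
every line in the polyhedron. Passing to slack variables, we may therefore write
$B_n$ as an affine image of
\[
P=\{s\in\R^m_+:\ Es=h\},
\]
where $E$ has full row rank and $z=c's+c_0$. Let $\xi$ be the list of the entries
of $E$, $h$, $c$ and $c_0$. It has at most $(m+1)^2$ elements.

Each point $(\1_S,\sqrt{a(S)})$ is a vertex of $B_n$. Its preimage is a nonempty
face of $P$, and so contains a basic solution. By Cramer's rule,
$\sqrt{a(S)}=U(\xi)/V(\xi)$ for some polynomials $U,V$ with integer coefficients
and degree at most $m+1$, where $V(\xi)\ne0$.

The sums $a(S)$ take all values $0,1,\dots,2^n-1$. Let $p_1,\dots,p_M$ be the primes
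among them. Then $2^n/n\le M\le2^{n-1}$, because there are more than $k/\ln k$
primes up to $k$ for $k\ge17$ \cite{RS}. Write $\sqrt{p_j}=U_j(\xi)/V_j(\xi)$ as
above. For $I\subseteq[M]$,
\[
\prod_{j\in I}U_j(\xi)\prod_{j\notin I}V_j(\xi)
=\Big(\prod_{j\in[M]}V_j(\xi)\Big)\sqrt{\prod_{j\in I}p_j}\,.
\]
The square roots of distinct squarefree positive integers are linearly independent
over $\Q$ \cite{Bes}, so these $2^M$ numbers are linearly independent over $\Q$.
All of them lie in the rational span of the monomials in $\xi$ of degree at most
$M(m+1)$. Counting the monomials, we obtain
\[
2^M\le\big(M(m+1)+1\big)^{(m+1)^2}\le2^{2n(m+1)^2}.
\]
Hence $(m+1)^2\ge M/(2n)\ge2^n/(2n^2)$.
\end{proof}

\begin{remark}
A linear formulation of $\conv(K_0)$ gives one of $B_n$ with one more inequality,
so the bound carries over to $\conv(K_0)$. In the terminology of \cite{FGPRT}, the
slack matrix of $B_n$ has positive semidefinite rank $O(n^2)$ and nonnegative rank
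$2^{\Omega(n)}$. The proof depends on the irrational vertices of $B_n$. It says
nothing about rational polytopes or approximate formulations.
\end{remark}

\section{Conclusion}\label{sec:conclusion}

We have described the convex hull of the mean-risk set with indicator variables and
upper bounds, in the original space and by a semidefinite formulation of polynomial
size. In general there is no finite description in closed form, and the binary face
has no compact linear formulation.

Two questions remain. The number of matrix inequalities in Theorem~\ref{thm:sdp}
grows with $\log(\max_ia_i/\amin)$, and we have not been able to bound the size by
a polynomial in $n$ alone. We also do not know whether $\conv(F)$ has a compact
formulation that uses only conic quadratic constraints. We have not tested the
formulations computationally.

\section*{Appendix}

We show that the value $f(\bar x,\bar y)$ in Example~\ref{ex:three} is not
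constructible. The use of Galois groups for such statements follows Bajaj
\cite{Bajaj}.

Modulo $3$ we have $q\equiv s^4-s^3+s^2+s-1$, which has no root. Its constant term
is $2$, so a factorization into two monic irreducible quadratics would include
$s^2+1$, the only one with constant term $1$. But $q\equiv2s-1$ modulo $3$ and
$s^2+1$. Hence $q$ is irreducible modulo $3$. Modulo $7$ we have
\[
q\equiv(s-3)(s^3-s^2-2s+3),
\]
and the cubic factor has no root. By Dedekind's theorem, the Galois group of $q$
contains a $4$-cycle and a $3$-cycle, and so it is the full symmetric group on four
letters. It follows that there is no field strictly between $\Q$ and $\Q(p)$. Every
irrational element of $\Q(p)$ thus generates this field, whose normal closure has
degree $24$, and is not constructible.

Now consider
\[
\eta=\Big(\frac{11}{3}f(\bar x,\bar y)\Big)^2=\frac{(p+2)^2(p^2+4)}{p^2}\in\Q(p).
\]
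If $\eta$ were rational, then $(s+2)^2(s^2+4)-\eta s^2$ would be a monic rational
quartic with root $p$, and hence equal to $q$. This is impossible, because the
coefficients of $s^3$ are $4$ and $-4$. Therefore neither $\eta$ nor
$f(\bar x,\bar y)$ is constructible.

\end{document}
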